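\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\md}{\ {\rm mod}\ }
\newcommand{\loss}{{\rm loss}}
\newcommand{\pf}{\noindent {\bf Proof of the lemma.}\ }
\newcommand{\done}{\hfill $\blacksquare$ \bigskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The Erd\H os--Szemer\'edi conjecture for monic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

For finite subsets $S,T$ of a commutative ring, put
$$
S.T\ :=\ \{st : s\in S,\ t\in T\},\qquad S+T\ :=\ \{s+t : s\in S,\ t\in T\},
$$
and write $S^k$ and $kS$ for the $k$-fold product set and sumset.
Erd\H os and Szemer\'edi \cite{ES} conjectured that sets of integers satisfy
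\begin{equation}\label{conj}
|S^k|+|kS|\ \geq\ |S|^{k-o(1)}
\end{equation}
for each fixed $k\geq2$. For $k=2$ the exponents known over $\R$ and $\C$
are slightly above $4/3$ (see Solymosi \cite{Sol} and Basit and Lund
\cite{BL}), and those over $\C$ pass to $\C[x]$ by evaluation at a generic
point. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently disproved
(\ref{conj}) over $\R$, so it also fails for general subsets of $\C[x]$.

Croot and Hart \cite{CH} considered sets $S$ of $n$ {\it monic} polynomials.
They proved that, for some small absolute $c>0$, the bound $|S.S|<n^{1+c}$
forces $|S+S|\gg n^2$. Other results that assume a very small product set are
due to Bourgain and Chang \cite{BC} and P\'alv\"olgyi and Zhelezov \cite{PZ}
over $\Z$. Over $\C$ such results follow from the work of Mudgal \cite{Mu} and
of Gowers, Green, Manners and Tao \cite{GGMT}. Closest to this paper is a
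theorem of Zhang, Zeng and Wang \cite{ZZW}. It gives $|S+S|\geq n^{2-o(1)}$ in
a fixed number field, provided that $S$ is covered by $n^{1-\delta}$ cosets
of a multiplicative group of rank $o(\log n/\log\log n)$.

We prove the full conjecture (\ref{conj}) for monic polynomials, in the
following form.

\begin{theorem}\label{main}
Let $\eps>0$ and $k,\ell\geq2$, and let $n$ be sufficiently large. If $S$ is
a set of $n$ nonzero polynomials in $\C[x]$, no two of them proportional, then
$$
|S^\ell|\ <\ n^{\ell-\eps}\ \ \Longrightarrow\ \ |kS|\ \geq\ n^{k-\eps}.
$$
In particular $|S.S|+|S+S|\geq n^{2-o(1)}$, and for every fixed $c<1$,
$$
|S.S|\ <\ n^{1+c}\ \ \Longrightarrow\ \ |S+S|\ \geq\ n^{2-o(1)}.
$$
\end{theorem}

\noindent {\bf Remark 1.} Croot and Hart also showed that $|S^\ell|<n^c$
implies $|kS|>n^{k-f(c,k,\ell)}$, where $f\to0$ as $\ell\to\infty$. By
Theorem \ref{main}, $f$ can be taken arbitrarily small as soon as $\ell>c$.
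The range $\ell>c$ is optimal, as $S=\{x+1,\dots,x+n\}$ shows.
\bigskip

\noindent {\bf Remark 2.} The $o(1)$ in (\ref{conj}) cannot be removed. The set
$$
S\ =\ \{x^{k_1}+\cdots+x^{k_m}\ :\ iM\leq k_i<(i+1)M\}
$$
has $n=M^m$ elements and $|S+S|=(M(M+1)/2)^m$. Factoring out $x^{k_1}$ shows
that $|S.S|\leq(2M)^{2m-1}$. For $M=8^m$ both sizes are $O(2^{-m}n^2)$.
\bigskip

\noindent {\bf Remark 3.} For the small $c$ of \cite{CH}, the conclusion
$|S+S|\gg n^2$ proved there is sharper than ours by a factor $n^{o(1)}$. We
have not determined whether it persists for all $c<1$. If it does, the implied
constant must tend to $0$ as $c\to1$, by the example above with $m$ fixed.
Our argument does not apply to $\Z$, because Theorem \ref{poly} below
relies on differentiation.
\bigskip

Theorem \ref{main} follows from an asymmetric statement. It shows that a
failure of the sum-product conjecture in $\C(x)$ requires many elements that
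differ only by scalars.

\begin{theorem}\label{asym}
Let $\eps>0$ and $c\geq1$, and let $n$ be sufficiently large. Suppose that
$S\subseteq\C(x)^*$ has $n$ elements, at most $\mu$ of which are proportional
to any one function. Let $B\subseteq\C(x)$ and $D\subseteq\C(x)^*$ be nonempty
sets of at most $n^c$ elements. Then
$$
|S+B|\ \geq\ n^{1-\eps}|B|\qquad{\rm or}\qquad |S.D|\ \geq\ n^{1-\eps}|D|/\mu .
$$
\end{theorem}

\noindent {\bf Remark.} Both theorems extend to any number of variables, by
restriction to a generic line.
\bigskip

We need some notation. Logarithms are to base $2$, and $H$ and $I$ denote
entropy and mutual information. For $\alpha\in\C$ let $v_\alpha(f)$ be the
order of $f\in\C(x)$ at $\alpha$. For $f\neq0$ put
$$
\dv f\ :=\ (v_\alpha(f))_{\alpha\in\C}\ \in\ {\cal D}\ :=\ \bigoplus_{\alpha\in\C}\Z .
$$
Two functions have the same divisor exactly when they are proportional. The
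{\it support} of a subgroup of $\cal D$ is the set of $\alpha$ at which some
element has a nonzero coordinate. For $j\geq1$, we say that $f$ and $g$
{\it agree to $j$ digits at $\alpha$} if $v_\alpha(f/g-1)\geq j$. This
equivalence relation respects products and quotients.

Our main step is a bound for rich lines whose slopes lie in a group of
logarithmic rank.

\begin{theorem}\label{lines}
Let $\eps>0$ and let $L$ be sufficiently large. Let $Z,B\subseteq\C(x)$ have
at most $2^L$ elements each, and let $\Gamma\leq\cal D$ have rank at most $L$.
Let $\cal F$ be a finite family of pairs $(\gamma,F)$, where
$\dv\gamma\in\Gamma$ and $F$ is a set of at least $2^{\eps L}$ points
$(z,b)\in Z\times B$ on which $z-\gamma b$ is constant. Suppose that for each
triple $(z,b,g)$, at most $\mu$ of the pairs have $(z,b)\in F$ and
$\dv\gamma=g$. Then
$$
\sum_{(\gamma,F)\in\cal F}|F|\ \leq\ \mu\,2^{\eps L}|Z||B|.
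$$
\end{theorem}

The next theorem supplies the group $\Gamma$. It transfers to $\Z^N$ a theorem
of Cohen and Zakharov \cite{CZ} on moderate doubling in $\F_2^N$.

\begin{theorem}\label{structure}
For every $\eta>0$ there is a $C$ with the following property. If $X,Y$ are
independent finitely supported random variables in $\Z^N$, then some subgroup
$\Gamma$ of rank at most $C(H(X)+H(Y))$ satisfies
$$
H(Y\md\Gamma\mid X+Y)\ \leq\ \eta\,(H(X)+H(Y)).
$$
\end{theorem}

Characteristic zero enters only through the following fact, proved in the last
section. Its proof uses the interpolation method that Brakensiek, Chen,
Putterman, Zhang and Zheng \cite{BCPZZ} introduced for decoding Reed--Solomon
codes (see also \cite{Je,HKS}).

\begin{theorem}\label{poly}
Let $0<\sigma<1$ and $j=4\lceil2/\sigma\rceil$. For every $q\geq1$ there is a
$\kappa=\kappa(\sigma,q)$ with the following property. Let $\Gamma\leq\cal D$
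have rank $r\geq1$ and support $\Sigma$, and suppose that its elements are
determined by their coordinates at $\alpha_1,\dots,\alpha_r\in\Sigma$. Let
$\Lambda_\alpha\subseteq\C(x)^*$ $(\alpha\in\Sigma)$ and
$J_1,\dots,J_r\subseteq\Z$ be sets of size at most $q$. Then each coset of
$\Gamma$ contains at most $(r+1)^\kappa$ divisors of functions $\gamma$ such that

$\bullet$ $v_{\alpha_i}(\gamma)\in J_i$ for every $i$, and

$\bullet$ for at least $\sigma|\Sigma|$ points $\alpha\in\Sigma$, the function
$\gamma$ agrees to $j$ digits at $\alpha$ with a member of $\Lambda_\alpha$.
\end{theorem}

The only outside results we use are the entropic polynomial Freiman--Ruzsa
theorem and the entropic Balog--Szemer\'edi--Gowers lemma
\cite[Theorem 1.8 and Appendix A]{GGMT}. For random variables in a finite
$\F_2$-vector space, let $d[X;Y]=H(X'+Y')-H(X)/2-H(Y)/2$, where $X',Y'$ are
independent copies of $X,Y$. Let $U_V$ be uniform on $V$.

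\begin{theorem}\label{pfr}
{\rm (i)} For every $T$ there is a subspace $V$ with
$d[T;U_V]\leq\frac{11}2d[T;T]$.

{\rm (ii)} If $T_1+T_2+T_3=0$, then the average over $t\sim T_2$ of
$d[(T_1|T_2=t);(T_3|T_2=t)]$ is at most
$3I(T_1:T_3)+2H(T_2)-H(T_1)-H(T_3)$.
\end{theorem}

The bound in (ii) equals $I(T_1:T_2)+I(T_1:T_3)+I(T_2:T_3)$, since any two of
the $T_i$ determine the third. In (i) we have
$d[T;U_V]=H(T\md V)+(\dim V-H(T))/2$, and this is at least
$|\dim V-H(T)|/2$. Hence
\begin{equation}\label{pfr2}
H(T\md V)\ \leq\ 11\,d[T;T],\qquad \dim V\ \leq\ H(T)+11\,d[T;T].
\end{equation}

\section{Proof of Theorems \ref{main} and \ref{asym}}

\subsection{Finding the slopes}

Suppose that both inequalities of Theorem \ref{asym} fail. Let $a\in S$ and
$d\in D$ be independent and uniform, and put $X=\dv a$ and $Y=\dv d$. Then
$$
H(a\mid ad)\ =\ H(a,d)-H(ad)\ >\ \eps\log n+\log\mu .
$$
Theorem \ref{structure}, with $\eta=\eps/(2+2c)$, gives a group $\Gamma_0$ of
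rank $O_{\eps,c}(\log n)$ such that
$H(Y\md\Gamma_0\mid ad)\leq(\eps/2)\log n$. Therefore
$$
H(a\mid ad,\ Y\md\Gamma_0)\ \geq\ (\eps/2)\log n+\log\mu .
$$
Fix a coset of $\Gamma_0$ for which this conditional entropy is at least its
average, and let $G$ be the set of elements of $D$ with divisor in that coset.
Let $\nu(z)\leq n$ count the pairs $(a,g)\in S\times G$ with $ag=z$. We have
shown that the mean of $\log\nu(ag)$ over $S\times G$ is at least
$(\eps/2)\log n+\log\mu$. So, if
$$
Z\ :=\ \{z\ :\ \nu(z)\geq\mu n^{\eps/4}\},
$$
then at least $(\eps/4)n|G|$ pairs have $ag\in Z$. Also
$\mu n^{\eps/4}|Z|\leq n|G|$.

\subsection{Counting incidences}

For $g\in G$ and $s\in S+B$ put
$$
F_{g,s}\ :=\ \{(ag,b)\ :\ a\in S,\ b\in B,\ a+b=s,\ ag\in Z\}.
$$
On this set $z+gb=gs$, so it lies on a line of slope $\gamma=-g$. The sizes of
these sets add up to at least $(\eps/4)n|G||B|$. Those with fewer than
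$n^{\eps/2}$ points contribute at most
$n^{\eps/2}|G||S+B|<n^{1-\eps/2}|G||B|$. The others therefore contribute at least
\begin{equation}\label{many}
(\eps/8)\,n|G||B|\ \geq\ (\eps/8)\,\mu n^{\eps/4}|Z||B|.
\end{equation}

A triple $(z,b,\dv g)$ determines $\dv a$. It thus leaves at most $\mu$
choices for $a$, and each choice determines $g$ and $s$. Let $\Gamma$ be
generated by our coset of $\Gamma_0$. Choose $C=C(\eps,c)$ so that
$L=C\log n$ bounds $\log|Z|$, $\log|B|$ and the rank of $\Gamma$. Theorem
\ref{lines}, with $\eps/(8C)$ in place of $\eps$, bounds the contribution in
(\ref{many}) by $\mu n^{\eps/8}|Z||B|$. For large $n$ this is a contradiction,
and Theorem \ref{asym} follows.

For Theorem \ref{main}, put $c=\max(k,\ell)$ and $\eps'=\eps/c$. If
$|S^\ell|<n^{\ell-\eps}$, then $|S.S^i|<n^{1-\eps'}|S^i|$ for some
$1\leq i<\ell$. Apply Theorem \ref{asym} with $\mu=1$, $D=S^i$ and
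$B=S,2S,\dots,(k-1)S$ in turn. This gives
$|kS|\geq n^{1+(k-1)(1-\eps')}\geq n^{k-\eps}$.

\section{Proof of Theorem \ref{lines}}

We will show that, for many points $(z,b)$ of a rich line, $\dv\gamma$ can be
recovered from $(z,b)$ and a short message. The message describes two sets
$C\subseteq Z$ and $C'\subseteq B$ that contain the coordinates of these
points. We call them {\it containers}, after the method of Kleitman and
Winston \cite{KW}. At a typical $\alpha$ the containers either predict
$v_\alpha(\gamma)$ exactly or confine the first $j$ digits of $\gamma$ to a
short list. Theorem \ref{poly} handles the second case. Valuations are also
recovered from trees of balls in \cite{ZZW}, with a loss of $O(\log\log n)$
bits per place; here we can afford only a small fraction of a bit.

\subsection{A lemma about heavy balls}

In this subsection and the next, fix $\alpha$ and write $v=v_\alpha$. The
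{\it ball of level $t\in\Z$} about $z$ is $\{y\in\C(x):v(y-z)\geq t\}$. Any two
balls are nested or disjoint. The {\it density} of a ball $W$ in a finite set
$C$ is $|C\cap W|/|C|$.

Call $\gamma$ {\it $(j,\theta)$-visible} at $\alpha$ for $(C,C')$ if
$\gamma=(z-\tilde z)/(b-\tilde b)$ for some $z\neq\tilde z$ and
$b\neq\tilde b$ such that

$\bullet$ the balls of level $v(z-\tilde z)+j$ about $z$ and $\tilde z$ have
density $>\theta$ in $C$;

$\bullet$ the balls of level $v(b-\tilde b)+j$ about $b$ and $\tilde b$ have
density $>\theta$ in $C'$.

\begin{lemma}\label{heavy}
There is a set $\Lambda(\alpha,C,C',\theta)$ of at most $\theta^{-4}$ nonzero
functions such that, for $j\geq1$, every $(j,\theta)$-visible $\gamma$ agrees
to $j$ digits with one of them.
\end{lemma}

\pf Among the sets $C\cap W$, where $W$ is a ball of density $>\theta$, the
minimal ones are disjoint. Choosing one element from each gives a set of fewer
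than $1/\theta$ elements that meets all such balls. Do the same for $C'$. If
$w,\tilde w$ are chosen elements in the two balls about $z,\tilde z$, then
$w-\tilde w$ agrees with $z-\tilde z$ to $j$ digits. The same holds for
$b-\tilde b$. So we may take for $\Lambda$ the quotients of nonzero differences
of chosen elements. \done

\subsection{A lemma about predicting valuations}

A {\it state} is a triple $(F,C,C')$, where $F\subseteq C\times C'$ is a
nonempty set of points on a line $z=\gamma b+s$. The map
$z\mapsto(z-s)/\gamma$ sends a ball $W$ of level $t$ to a ball $W'$ of level
$t-v(\gamma)$. The density of $W$ in $F$ means the proportion of points of $F$
with $z\in W$, or equivalently with $b\in W'$.

Fix an integer $K\geq1$. The state is {\it regular} at $\alpha$ if the
following holds for every integer $k\geq1$: whenever $W$ has density
$\geq2^{-k}$ in $F$, the densities of $W$ in $C$ and of $W'$ in $C'$ both exceed
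$2^{-Kk}$.

\begin{lemma}\label{predict}
Given $K,j\geq1$ and $0<\delta<1$, there are $N$, $\theta>0$, and
integer-valued functions $p_1,\dots,p_N$ of $(\alpha,C,C',z,b)$ with the
following property. For every state that is regular at $\alpha$ and has
$|F|>1/\theta$, either $\gamma$ is $(j,\theta)$-visible for $(C,C')$, or
$$
{\rm Prob}\,\big(p_\tau\neq v(\gamma)\big)\ \leq\ \delta,
$$
where $\tau\in\{1,\dots,N\}$ and $(z,b)\in F$ are independent and uniform.
\end{lemma}

\pf Let $N=\lceil2j/\delta\rceil$, and let $\eta_1\leq\delta/6$ be a power of
$1/2$. Put
$$
\theta_i=\eta_i^K,\qquad\eta_{i+1}=\eta_i\theta_i,\qquad\theta=\theta_{N+1}.
$$
Let $d_i(z)$ be the least level at which the ball about $z$ has density
$\leq\theta_i$ in $C$. Define $d_i'(b)$ in the same way from $C'$. These levels
exist because $|C|,|C'|\geq|F|>1/\theta$. We take $p_i=d_i(z)-d_i'(b)$.

For a point of $F$, let $n_i(z)$ be the least level at which the ball about $z$
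has density $<\eta_i$ in $F$. Call this ball its $i$th {\it exit ball}.
Distinct $i$th exit balls are disjoint, and $n_1\leq\dots\leq n_{N+1}$.

Call a point {\it deep} if $n_{N+1}(z)\geq n_1(z)+j$. Suppose first that the
deep points make up a proportion $\geq\eta_1$ of $F$. Then two of them,
$(z,b)$ and $(\tilde z,\tilde b)$, have different first exit balls. So
$t=v(z-\tilde z)$ is smaller than both $n_1(z)$ and $n_1(\tilde z)$. The balls
of level $t+j$ about $z$ and $\tilde z$ then have density $\geq\eta_{N+1}$ in
$F$. By regularity, $\gamma$ is $(j,\theta)$-visible.

Suppose instead that the proportion of deep points is less than $\eta_1$. Any
other point has $n_i<n_{i+1}$ for fewer than $j$ indices $i$. Hence
$${\rm Prob}(n_\tau\neq n_{\tau+1})\ \leq\ \eta_1+j/N.$$

Now fix $i$, and consider the points with $n_i=n_{i+1}$. Their $i$th exit balls
have density $<\eta_{i+1}$ in $F$. At most $1/\theta_i$ of these disjoint balls
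have density $>\theta_i$ in $C$, and together they hold a proportion at most
$\eta_{i+1}/\theta_i\leq\eta_1$ of $F$. Discard them, and do likewise for $C'$.
For each remaining point, regularity shows that the ball of level $n_i(z)-1$
has density $>\theta_i$ in $C$. Thus $d_i(z)=n_i(z)$. In the same way
$d_i'(b)=n_i(z)-v(\gamma)$, and so $p_i=v(\gamma)$. The total probability of
error is at most $3\eta_1+j/N\leq\delta$. \done

Apply the lemma with $j=1$, and collect the numbers $p_\tau$ together with the
valuations of the members of $\Lambda(\alpha,C,C',\theta)$. This gives the
following consequence.

\begin{lemma}\label{shortlist}
There are $q_0=q_0(K,\delta)$ and sets $J(\alpha,C,C',z,b)$ of at most $q_0$
integers with the following property. In every state that is regular at
$\alpha$ and has $|F|>q_0$, we have $v(\gamma)\in J$ for a proportion at least
$1-\delta$ of the points of $F$.
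\end{lemma}

\subsection{An iterative argument}

We may assume $\eps<1$. Put $\delta=\eps/10$, and choose parameters in the
following order. First take $K$ so large that
\begin{equation}\label{Kchoice}
\big(3e(1+K/2)\big)^{2/K}\ \leq\ 2^\delta ;
\end{equation}
in particular $2/K\leq\delta$. Let $q_0$ and $J$ come from Lemma
\ref{shortlist}. Next take $\sigma$ so small that
\begin{equation}\label{schoice}
\sigma^{-8\sigma}(1+\sigma q_0)\ \leq\ 2^\delta .
\end{equation}
Put $j=4\lceil2/\sigma\rceil$. Let $N$, $\theta$ and $p_\tau$ come from Lemma
\ref{predict}, applied with $\sigma\delta$ in place of $\delta$. Finally put
$\theta_*=2^{-1/\sigma}\theta$ and $q=\max(q_0,\theta_*^{-4})$. All these
numbers depend only on $\eps$.

Let $r\leq L$ be the rank of $\Gamma_0:=\Gamma$. For $i=1,\dots,r$, let
$\Sigma_i$ be the (finite) support of $\Gamma_{i-1}$, and choose
$\alpha_i\in\Sigma_i$ uniformly at random. Let $\Gamma_i$ consist of the
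elements of $\Gamma_{i-1}$ that vanish at $\alpha_i$. The rank drops by one
each time, so $\Gamma_r=0$. Also choose $\tau_1,\dots,\tau_r\in\{1,\dots,N\}$
uniformly and independently.

For each $(\gamma,F)\in\cal F$ we start from the state $(F,Z,B)$ and carry out
$r$ steps. Step $i$ has two parts.
\bigskip

(a) Suppose that the state is not regular at $\alpha_i$. Then for some $k$,
a ball has density $\geq2^{-k}$ in $F$ and density $\leq2^{-Kk}$ in one of the
containers. Enlarge it to the largest ball that has density $\leq2^{-Kk}$ in
that container. Restrict both $F$ and that container to the enlarged ball. We
call this a {\it cut of size $k$}. Repeat until the state is regular at
$\alpha_i$.
\bigskip

(b) Call $i$ a {\it failure} if $p_{\tau_i}\neq v_{\alpha_i}(\gamma)$ for a
proportion greater than $\delta$ of $F$. Delete from $F$ the points with
$v_{\alpha_i}(\gamma)\notin J$. If $i$ is not a failure, also delete the points
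with $p_{\tau_i}\neq v_{\alpha_i}(\gamma)$.
\bigskip

A cut of size $k$ divides $|C||C'|$ by at least $2^{Kk}$, so the sizes of all
the cuts add up to at most $2L/K$. Such a cut divides $|F|$ by at most $2^k$.
Part (b) keeps a proportion at least $1-2\delta\geq2^{-4\delta}$ of $F$, as
long as $|F|>q_0$. By induction, $F$ always retains a proportion at least
$2^{-5\delta L}$ of its original points. Thus $|F|\geq2^{\eps L/2}$ throughout,
and Lemmas \ref{predict} and \ref{shortlist} apply at every step. Let $F^*$ be
the final set.

Let $E_i$ be the set of $\alpha\in\Sigma_i$ at which $\gamma$ is
$(j,\theta_*)$-visible for the containers held at the {\it start} of step $i$.
This set is determined before $\alpha_i$ and $\tau_i$ are drawn. Let $t$ be the
first index with $|E_t|\geq\sigma|\Sigma_t|$, and put $t=r+1$ if there is none.

We claim that the expected number of failures $i<t$ is at most $4\sigma L$.
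Each such failure falls under one of three cases.

\begin{enumerate}
\item Part (a) of step $i$ shrinks a container by a factor greater than
$2^{1/\sigma}$. This happens for at most $2\sigma L$ indices.

\item Case 1 does not hold, and $\gamma$ is $(j,\theta)$-visible at $\alpha_i$
after part (a). Then it was $(j,\theta_*)$-visible before part (a), so
$\alpha_i\in E_i$. The probability that $i<t$ and $\alpha_i\in E_i$ is at most
$\sigma$.

\item After part (a), $\gamma$ is not $(j,\theta)$-visible at $\alpha_i$. The
state at that moment is independent of $\tau_i$. By Lemma \ref{predict} and
Markov's inequality, a failure then has probability at most $\sigma$.
\end{enumerate}

This proves the claim. Call $(\gamma,F)$ {\it good} if it has at most
$8\sigma L$ failures $i<t$. Each pair is good with probability at least $1/2$.
We may therefore fix the $\alpha_i$ and $\tau_i$ so that the good pairs account
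for at least half of $\sum_{\cal F}|F|$.

\subsection{Conclusion of the proof of Theorem \ref{lines}}

Let $(\gamma,F)$ be good and let $(z,b)\in F^*$. We recover $\dv\gamma$ from
$(z,b)$ and a message in three parts.

The first part lists the cuts in order, giving for each its step, its size and
the container affected. Put $R=\lfloor2L/K\rfloor$. There are at most $3^R$
sequences of sizes and containers, and at most $\binom{r+R}R$ ways to assign
the steps. By (\ref{Kchoice}) this makes at most $2^{\delta L}$ possibilities.
The ball used in a cut of size $k$ is the largest ball about $z$ (or about $b$)
of density $\leq2^{-Kk}$ in the current container. So we can now reconstruct
the containers at all times, and with them all the lists $J$ and predictions
$p_{\tau_i}$.

The second part gives $t$ and the failures $i<t$. For each of these failures it
also gives the position of $v_{\alpha_i}(\gamma)$ in its list $J$. By
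(\ref{schoice}), the number of possibilities is at most
$$
(r+1)\sum_{m\leq8\sigma L}\binom rm q_0^m\ \leq\
(r+1)\,\sigma^{-8\sigma L}(1+\sigma q_0)^r\ \leq\ (L+1)2^{\delta L}.
$$
For the other $i<t$ we have $v_{\alpha_i}(\gamma)=p_{\tau_i}$. So we know the
coset of $\Gamma_{t-1}$ that contains $\dv\gamma$. If $t=r+1$ this determines
$\dv\gamma$.

If $t\leq r$, apply Theorem \ref{poly} to $\Gamma_{t-1}$ and the points
$\alpha_t,\dots,\alpha_r$. Use the lists $J$ of steps $t,\dots,r$, and the sets
$\Lambda(\alpha,C,C',\theta_*)$ for the containers at the start of step $t$.
Since $|E_t|\geq\sigma|\Sigma_t|$, Lemma \ref{heavy} shows that $\gamma$
satisfies the conditions of that theorem. At most $(L+1)^\kappa$ candidates for
$\dv\gamma$ remain, and the third part of the message selects one.

Each triple $(z,b,\dv\gamma)$ comes from at most $\mu$ pairs. Hence
$$
\sum_{\cal F}|F|\ \leq\ 2^{1+5\delta L}\sum_{\rm good}|F^*|\ \leq\
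2^{1+7\delta L}(L+1)^{\kappa+1}\mu|Z||B|,
$$
which is at most $\mu2^{\eps L}|Z||B|$ for large $L$.

\section{Proof of Theorem \ref{structure}}

We first prove a conditional form of the theorem of Cohen and Zakharov
\cite{CZ}. The argument follows their strategy, which builds on \cite{GGMT}. We
then pass to $\Z^N$ by repeated reduction modulo $2$, an idea taken from Green,
Manners and Tao \cite{GMT}.

\subsection{Two lemmas in characteristic two}

In this subsection each random variable $X$ takes values in a finite
$\F_2$-vector space and carries a {\it label} $u$, which is another random
variable with finitely many values. We write $H[X]=H(X|u)$. Independence
includes the labels, and a sum carries the labels of all its terms. The
notation $(X|X')$ means $X$ with $X'$ and the label of $X'$ added to its label.
For independent $X,Y$ with labels $u,w$, and for a subspace $V$, put
\begin{eqnarray*}
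s[X;Y]&:=&H[X]+H[Y]-H[X+Y]\ =\ H(Y\mid X+Y,u,w),\\
\loss_V[X]&:=&H[X]-H[X\md V]\ =\ H(X\mid X\md V,u).
\end{eqnarray*}
Call $X$ {\it $\lambda$-free} if $\loss_V[X]\leq\lambda\dim V$ for all $V$.
Enlarging the label preserves this property.

\begin{lemma}\label{free}
Given $X_1,\dots,X_m$ and $\lambda>0$, there is a subspace $V$ of dimension at
most $\lambda^{-1}\sum H[X_i]$ such that every $X_i\md V$ is $\lambda$-free.
\end{lemma}

\pf Choose $V$ to maximize $\sum\loss_V[X_i]-\lambda\dim V$. Comparison with
the zero subspace bounds the dimension. Comparison with the subspaces
containing $V$ gives freeness. \done

\begin{lemma}\label{sidon}
For every $\eta>0$ there is a $\lambda>0$ such that independent $\lambda$-free
variables $X,Y$ always satisfy $s[X;Y]\leq\eta(H[X]+H[Y])$.
\end{lemma}

\pf The statement is trivial for $\eta=1/2$. Suppose that it holds for some
$\eta\leq1/2$ and $\lambda$, and put $\tau=\eta^2/200$. We may assume
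$\lambda\leq\tau$. We will prove it for $\eta-\tau$ and $\lambda\tau/8$, which
suffices by iteration.

Write $s=s[X;Y]$ and $h=H[X]+H[Y]$. Suppose that $X,Y$ are
$(\lambda\tau/8)$-free and that $s>(\eta-\tau)h$. Take independent copies
$X_1,X_2$ of $X$ and $Y_1,Y_2$ of $Y$. Apply Lemma \ref{free} to
$$
X,\quad Y,\quad X_1+X_2,\quad Y_1+Y_2,\quad X_1+Y_2 .
$$
The resulting subspace has dimension at most $4h/\lambda$. On passing to the
quotient, $X$ and $Y$ each lose at most $\tau h/2$, so $s$ falls by at most
$\tau h$, while $h$ does not increase. We may thus assume instead that these
five variables are $\lambda$-free and that
$$
s\ >\ (\eta-2\tau)h\ \geq\ \eta h/2\ >\ 0 .
$$

Put $T_0=X_1+X_2+Y_1+Y_2$, and
$$
T_1=X_1+Y_1,\qquad T_2=Y_1+X_2,\qquad T_3=X_1+X_2,
$$
so that $T_1+T_2+T_3=0$. Let $X'=(X_1|X_1+Y_2)$ and $Y'=(Y_1|Y_1+X_2)$.
Conditioning throughout on the four original labels, we have
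\begin{eqnarray*}
2s+I(T_1:T_3|T_0)&=&s[X_1+X_2;Y_1+Y_2]\\
&&{}+s[(X_1|X_1+X_2);(Y_1|Y_1+Y_2)],\\
2s+I(T_1:T_2|T_0)&=&s[X_1+Y_2;Y_1+X_2]+s[X';Y'].
\end{eqnarray*}
Indeed, by the chain rule both sides of the first identity equal
$2h-H(T_0)-H(T_1|T_0,T_3)$. The second is the same with $T_2$ in place of $T_3$.

On each right-hand side the four variables are $\lambda$-free and have total
entropy $2h$. So each right-hand side is at most $2\eta h$, and both mutual
informations are at most $4\tau h$. Exchanging $X_1$ and $X_2$ gives the same
bound for $I(T_2:T_3|T_0)$. The second identity also gives
\begin{equation}\label{lower}
s[X';Y']\ \geq\ 2s-2\eta(h-s)\ \geq\ (\eta^2-4\tau)h\ =\ 196\tau h .
\end{equation}

Let $u',w'$ be the labels of $X',Y'$. Fixing them amounts to fixing $T_0$,
$T_2$ and the four original labels. Let $T$ be $T_1=X'+Y'$ under this
conditioning; then $T_3$ is a translate of $T$. By Theorem \ref{pfr}(ii), the
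average of $d[T;T]$ is at most $12\tau h$. The average of $H(T)$ is at most
$h$. The summands $X'$ and $Y'$ are independent, so
$H(Y'\md V)\leq H(T\md V)$ under this conditioning. Thus (\ref{pfr2}) gives
subspaces $V=V(u',w')$ for which, on average,
$$
H(Y'\md V)\ \leq\ 132\tau h,\qquad\dim V\ \leq\ 2h .
$$

Now take $V=V(\tilde u,w')$, where $\tilde u$ is an independent copy of $u'$.
The two averages are unchanged. Conditioning on $(\tilde u,w')$ does not affect
$(X',u')$, which is $\lambda$-free. Under this conditioning,
\begin{eqnarray*}
H(Y'\mid X'+Y',u')&\leq&H(Y'\md V)+H(X'\mid X'\md V,u')\\
&\leq&H(Y'\md V)+\lambda\dim V .
\end{eqnarray*}
Averaging gives $s[X';Y']\leq134\tau h$, which contradicts (\ref{lower}). \done

\subsection{Resumption of the proof of Theorem \ref{structure}}

Take $\lambda$ from Lemma \ref{sidon}, and put $R=(H(X)+H(Y))/\lambda$. We
construct subgroups $\Z^N=M_0\supseteq M_1\supseteq\cdots$ of finite index.
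Write $X_i=X\md M_i$ and $Y_i=Y\md M_i$.

Given $M_i$, fix representatives for its cosets. Subtract from $X$ the
representative of $X_i$, and reduce modulo $2M_i$. This gives a variable in the
$\F_2$-space $M_i/2M_i$, which we label by $X_i$. Do the same for $Y$. Lemma
\ref{free} provides a subspace of dimension at most $R$ modulo which both
variables are $\lambda$-free. Let $M_{i+1}$ be its preimage in $M_i$. By Lemma
\ref{sidon},
$$
H(Y_{i+1}\mid X_{i+1}+Y_{i+1},X_i,Y_i)\ \leq\
\eta\big(H(X_{i+1}|X_i)+H(Y_{i+1}|Y_i)\big).
$$
Since $X+Y$ and $Y_i$ determine $X_i$, the left side is at least
$H(Y_{i+1}\mid X+Y,Y_i)$. Summing over $i<t$ gives
$$
H(Y_t\mid X+Y)\ \leq\ \eta(H(X)+H(Y)).
$$

Let $\Gamma=\bigcap M_i$. As $Y$ has finite support, $Y_t$ and $Y\md\Gamma$
determine each other for large $t$. It remains to bound the rank $r$ of
$\Gamma$. The index of $M_t$ is at least $2^{t(N-R)}$. But $M_t$ contains
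$\Gamma+2^t\Z^N$, whose index is $O_\Gamma(2^{t(N-r)})$. Letting $t\to\infty$
gives $r\leq R$.

\section{Proof of Theorem \ref{poly}}

\subsection{A lemma about interpolation}

The next lemma is a version of the interpolation step of \cite{BCPZZ}. We
include a short proof, as we need no good bounds on the parameters.

\begin{lemma}\label{interp}
Let $c=\lceil2/\sigma\rceil$ and $j=4c$. There are $m$ and $W$, depending only
on $\sigma$ and $q$, with the following property. Let $\Sigma$ be a set of
$N\geq1$ complex numbers, and for each $\alpha\in\Sigma$ let $\Phi_\alpha$ be a
set of at most $q$ polynomials. Then there is a nonzero
$Q\in\C[X,Y_0,\dots,Y_W]$, of total degree at most $m$ in the $Y_i$, such that
$$
Q(x,f,f',\dots,f^{(W)})\ =\ 0
$$
whenever $\deg f<N$ and, for at least $\sigma N$ points $\alpha\in\Sigma$, $f$
is congruent modulo $(x-\alpha)^j$ to a member of $\Phi_\alpha$.
\end{lemma}

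\pf We may take $q$ to be an integer. Put $\rho=3cq$, $m=2\rho^{c+2}$ and
$M=cm$. Give $Y_i$ weight $i$. Let $U(w)$ count the monomials in
$Y_0,Y_1,\dots$ of degree at most $m$ and weight at most $w$. Let $U_*(w)$
count those among them of degree at most $m/2$.

Since $U$ grows polynomially, some multiple $W\geq0$ of $m$ maximizes
$U(W)\rho^{-W/m}$ among all such multiples. Then
$$
U(W-m)\ \leq\ U(W)/\rho,\qquad U(W+M+m)\ \leq\ \rho^{c+1}U(W).
$$
For $e\leq m/2$ and $1\leq t\leq m/2$, the map
$$
(Y_{i_1}\cdots Y_{i_e},\ t)\ \mapsto\ Y_0^t\,Y_{i_1+1}\cdots Y_{i_e+1}
$$
is injective. Hence $(m/2)U_*(w)\leq U(w+m)$, and so
$$
U_*(W+M)\ \leq\ U(W)/\rho .
$$

We seek $Q$ as a combination of the $mN\,U(W)$ monomials that have degree less
than $mN$ in $X$, degree at most $m$ in the $Y_i$, and weight at most $W$. For
each $\alpha\in\Sigma$ and $\phi\in\Phi_\alpha$, substitute $\alpha+T$ for $X$,
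and for $Y_i$ the $i$th derivative in $T$ of
$$
\phi(\alpha+T)+\sum_{k\geq j}\xi_kT^k,
$$
where the $\xi_k$ are indeterminates. We require the result to vanish modulo
$T^M$.

Let us count these linear conditions. In $Y_i$, the variable $\xi_k$ is
accompanied by $T^{k-i}$. So the coefficients of $1,T,\dots,T^{M-1}$ involve
only monomials $\xi_{k_1}\cdots\xi_{k_e}$ with $e\leq m$ and
$\sum k_i\leq W+M$. Replace each $\xi_k$ by $Y_{k-j}$. A monomial with
$e\leq m/2$ becomes one counted by $U_*(W+M)$. A monomial with $e>m/2$ becomes
one of weight at most $W+M-jm/2\leq W-m$. There are therefore at most
$2U(W)/\rho$ monomials, and the total number of conditions is at most
$$
Nq\cdot M\cdot2U(W)/\rho\ =\ \tfrac23\,mN\,U(W).
$$
So a nonzero $Q$ exists.

For $f$ as in the lemma, the polynomial $Q(x,f,\dots,f^{(W)})$ has degree less
than $2mN$. It has at least $\sigma NM\geq2mN$ zeros, counted with
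multiplicity, and so it vanishes. \done

\subsection{Conclusion of the proof of Theorem \ref{poly}}

Fix $\gamma_0$ with divisor in the given coset. Put $N=|\Sigma|$ and
$\Pi=\prod_{\alpha\in\Sigma}(x-\alpha)$. To each $\gamma$ with divisor in the
coset we attach
$$
f_\gamma\ :=\ \Pi\Big(\frac{\gamma'}\gamma-\frac{\gamma_0'}{\gamma_0}\Big)
\ =\ \sum_{\alpha\in\Sigma}\big(v_\alpha(\gamma)-v_\alpha(\gamma_0)\big)
\frac\Pi{x-\alpha}.
$$
These are polynomials of degree less than $N$, and they span a complex vector
space $\cal V$ of dimension at most $r$. The polynomial $f_\gamma$ and the
divisor $\dv\gamma$ determine each other, and each $v_{\alpha_i}(\gamma)$ is an
affine function of $f_\gamma$.

If $\gamma$ agrees with $\psi$ to $j$ digits at $\alpha\in\Sigma$, then
$v_\alpha(\gamma'/\gamma-\psi'/\psi)\geq j-1$. So $\psi$ determines $f_\gamma$
modulo $(x-\alpha)^j$. By Lemma \ref{interp}, all the $f_\gamma$ that we have
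to count satisfy a single equation $Q=0$. They are finite in number, because
the sets $J_i$ are finite. We count them by a standard argument with separants
(compare \cite{Ko,Je,Hu}).

Put $Q_0=Q$, and let $Q_{i+1}$ be the derivative of $Q_i$ with respect to the
highest variable $Y_k$ occurring in it. After at most $m$ steps we reach a
nonzero polynomial in $X$ alone. So each of our solutions satisfies $Q_i=0$ but
not $Q_{i+1}=0$, for some $i<m$. Fix $i$, let $\cal S$ be the set of these
solutions, and write $P=Q_i$ and $R=Q_{i+1}=\partial P/\partial Y_k$.

Define a derivation $\Delta$ of $\C[X,Y_0,\dots,Y_k][1/R]$ by $\Delta X=1$,
$\Delta Y_l=Y_{l+1}$ for $l<k$, and
$$
\Delta Y_k\ =\ -\frac1R\Big(\frac{\partial P}{\partial X}
+\sum_{l<k}Y_{l+1}\frac{\partial P}{\partial Y_l}\Big).
$$
When we substitute $x,f,\dots,f^{(k)}$ with $f\in\cal S$, this derivation
becomes $d/dx$. The operator $R\Delta$ preserves polynomials and raises their
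degree in the $Y_l$ by at most $m$. By induction,
\begin{equation}\label{derivs}
f^{(t)}\ =\ \frac{A_t}{R^{2t}}\,(x,f,\dots,f^{(k)})\qquad(f\in{\cal S}),
\end{equation}
where $A_t$ is a polynomial of degree at most $1+2tm$ in the $Y_l$.

A basis of $\cal V$ has nonzero Wronskian. Choose $x_0\in\C$ at which neither
this Wronskian nor any of the polynomials $R(x,f,\dots,f^{(k)})$, $f\in\cal S$,
vanishes. Every linear functional on $\cal V$ is then a combination of the
values $f^{(t)}(x_0)$ with $t<r$. Put $y=(f(x_0),\dots,f^{(k)}(x_0))$. By
(\ref{derivs}), each $v_{\alpha_i}(\gamma)$ is given on $\cal S$ by a polynomial
in $y$ of degree at most $1+2rm$, divided by $R(x_0,y)^{2r}$.

These $r$ valuations separate the elements of $\cal S$, and each takes at most
$q$ values. By Lagrange interpolation, every function on $\cal S$ is a
polynomial in them of degree at most $qr$. It is therefore a polynomial in $y$
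of degree at most $qr(1+2rm)$, divided by $R(x_0,y)^{2qr^2}$. Comparing
dimensions gives
$$
|{\cal S}|\ \leq\ \big(1+qr(1+2rm)\big)^{W+1}.
$$
There are at most $m$ sets $\cal S$, so the total is at most $(r+1)^\kappa$ for
a suitable $\kappa=\kappa(\sigma,q)$. This proves Theorem \ref{poly}, and with
it Theorems \ref{main}, \ref{asym} and \ref{lines}.

\end{document}
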